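\documentclass{article}
\usepackage{amsthm,amssymb,amsmath,enumerate,geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calT}{\mathcal T}
\newcommand{\calV}{\mathcal V}
\newcommand{\calY}{\mathcal Y}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trdeg}{trdeg}

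\title{Hecke orbits and algebraic independence on orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a lower bound, linear in the dimension, towards Andr\'e's generalized period conjecture for orthogonal Shimura varieties. Namely, at any complex point for $\SO(N-2,2)$ satisfying a weak Diophantine condition, the field of definition and the periods generate a field of transcendence degree at least $N/2$. In particular, at an algebraic point of the symmetric domain lying on no special divisor, at least $N/2$ of the values of modular functions and their derivatives are algebraically independent. Equality holds on the zero-dimensional Shimura varieties attached to CM fields. The main new ingredient is a zero estimate for Hecke orbits.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we prove a lower bound in the direction of Andr\'e's generalized period conjecture. The conjecture \cite[\S 23.4]{And04} predicts that the field of definition of a motive over $\bbC$, together with its periods, has transcendence degree at least the dimension of the motivic Galois group. It contains both Grothendieck's period conjecture and Schanuel's conjecture.

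We were led to this question by the zero-dimensional Shimura varieties studied by Sankaran \cite{San}. The arithmetic Siegel--Weil formula proved there accounts for the non-constant Fourier coefficients of a central derivative. For the ``big CM cycles'' of \cite[\S 5.2]{San}, the remaining coefficient is governed by Faltings heights \cite{AGHMP}, hence by periods, and it is natural to ask how independent such periods are. A big CM point has algebraic coordinates in an orthogonal symmetric domain. Our result applies to all algebraic points of the domain off the special divisors, including those whose image in the Shimura variety is transcendental.

We begin with the following data:
\begin{itemize}
\item a rational quadratic space $T$ of signature $(N-2,2)$, with $N\geq 3$, and an integral lattice $T_\bbZ\subset T$;
\item a vector $w_0\in T_\bbC$ with $(w_0,w_0)=0$ and $(w_0,\overline w_0)<0$; and
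\item a subspace $C\subset T$ of dimension $r$, with $0<r<N$.
\end{itemize}
The line $\bbC w_0$ determines a complex point $x$ of a Shimura variety $\calM_T$ for $\SO(T)$, at any neat level. Let $\bbQ(x)\subset\bbC$ be its residue field on the canonical model. The fibre $\calT_x$ of the de Rham bundle is a $\bbQ(x)$-structure on $T_\bbC$. We let $F_C$ denote the field generated over $\bbQ(x)$ by the \emph{periods} $(s,c)$, for $s\in\calT_x$ and $c\in C$, and define $F_T$ in the same way.

We assume that for every $\epsilon>0$,
\begin{equation}\label{eqn:D}
|(w_0,c)|\geq \exp(-\|c\|^{\epsilon})\qquad\text{for all but finitely many }c\in T_\bbZ.
\end{equation}
This implies that $w_0$ is orthogonal to no non-zero rational vector. When the line $\bbC w_0$ is defined over $\Qbar$, the converse holds by Liouville's inequality. Conditions of this kind are customary in results on large transcendence degree, cf.\ \cite{Phi,Wal}.

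\begin{theorem}\label{thm:main}
If \eqref{eqn:D} holds, then
\begin{equation}
\trdeg_\bbQ F_C\ \geq\ \frac{Nr}{N+r}\qquad\text{and}\qquad \trdeg_\bbQ F_T\ \geq\ \frac N2 .
\end{equation}
\end{theorem}

The second bound is attained at big CM points. At other points it falls short of the conjecture, which predicts as much as $N(N-1)/2$.

When $x$ is algebraic, the relevant conjecture is Grothendieck's; see \cite{Chu,BC,KSV} for earlier work. Much stronger results over $\Qbar$ have recently been announced in \cite{OAI}, which we know only through its use in \cite{Wan}, and we claim no novelty in that case. The point of Theorem \ref{thm:main} is that $x$ may be transcendental, and then Grothendieck's conjecture says nothing. Functional transcendence \cite{BT} treats very general points, but not specified ones. For algebraic $\bbC w_0$, the generalization of Schneider's theorem by Cohen and Shiga--Wolfart \cite{Coh,SW} shows that $x$ is transcendental unless it is special. We know of no published bound at these points that grows with $N$.

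For the proof, we embed $\calM_T$ as a special cycle in a Shimura variety of very large dimension, and regard the periods as the coordinates of a point of a flat bundle over it. The Hecke orbit of this point lies on comparatively few horizontal leaves, so there are functions that are very small on a large part of the orbit. The main work is to show that they cannot vanish there. Hecke correspondences play the role that translations play in the zero estimates of Masser and W\"ustholz \cite{MW,Wus}. They have appeared in transcendence proofs before, notably in \cite{BDGP}. Here the key fact is that they \emph{expand} finite families of subvarieties (Proposition \ref{prop:expand}). The last section spells out the theorem for CM points, modular functions and K3 surfaces.

\section{Preliminaries}

\subsection{Orthogonal Shimura varieties}\label{sec:Sh}

Let $V$ be a rational quadratic space of signature $(*,2)$ and dimension at least three, and let $G=\SO(V)$. Let $\calD$ be a component of the cone
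\[
\{w\in V_\bbC\mid (w,w)=0,\ (w,\overline w)<0\},
\]
with stabilizer $G(\bbR)^+$. For a neat compact open subgroup $K\subset G(\bbA_f)$, the Shimura variety $\calM$ has complex points $G(\bbQ)^+\backslash(\calD/\bbC^\times\times G(\bbA_f)/K)$. It carries a flat bundle $\calV$ with fibre $V_\bbC$, and a tautological line bundle $\omega\subset\calV$. We will use the following facts.

\begin{enumerate}[(S1)]
\item The variety $\calM$, the bundles $\omega\subset\calV$, the connection, and the action of the Hecke correspondences are defined over $\bbQ$. If $V=T\oplus\bbQ^e$, with the standard form on $\bbQ^e$, then $\calV$ pulls back to $\calT\oplus\calO^e$ on $\calM_T$, over $\bbQ$. See \cite[Ch.\ III]{Mil}.

\item There is a smooth projective toroidal compactification over $\bbQ$, with canonical extensions $\overline\omega\subset\overline\calV$ whose formation commutes with pullback \cite{Har}. The Hodge norms of their sections grow at most logarithmically at the boundary \cite{CKS}. A power of $\overline\omega$ comes from a very ample bundle on the Baily--Borel compactification, and the $\omega$-degree of a subvariety is proportional to its volume \cite{Mum}. The bundles $\overline\omega$ and $F^1(\wedge^2\overline\calV)$ are nef, being smallest steps of Hodge filtrations \cite{Kaw}. Hence so is $\overline\calV\otimes\overline\omega$, whose graded pieces are $\overline\omega^2$, $F^1(\wedge^2\overline\calV)$ and $\calO$.

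\item Suppose that a smooth irreducible variety maps to $\calM$ with image of dimension $e\geq5$. Lift the map to universal covers, and let $W\subset V$ be the smallest subspace such that $W_\bbC$ contains the resulting lines. The Hodge endomorphisms of $W$ at a very general point form a field $E$, independent of the point, and $\dim_EW>e$. If $E=\bbQ$, then the monodromy group is Zariski dense in $\SO(W)$. See \cite{Zar} and \cite[Theorem 1]{And92}.

\item Let $L$ be an integral lattice of signature $(*,2)$ whose discriminant group has $c$ generators, and whose rank is large in terms of $c$. Then the covolume of $\mathrm O(L)$ is $\gg|\det L|$, with a constant depending only on the rank. Indeed, in Siegel's formula \cite[\S\S 2--3]{GHS} the main factor is $|\det L|^{(\operatorname{rk}L+1)/2}$, and the local densities and the number of spinor genera divide it by $\ll|\det L|^{O(c)}$.
\end{enumerate}

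\subsection{Degrees and multiplicities}\label{sec:deg}

Let $Y$ be a smooth equidimensional open subset of a projective variety, and $\calH$ a nef line bundle with a section $1$ that does not vanish on $Y$. A function on $Y$ has \emph{degree at most $m$} if it extends to a section of $\calH^m$. By a \emph{subvariety} we mean a closed irreducible subset $Z\subset Y_\bbC$, and we set
\[
\deg Z=\calH^{\dim Z}\cdot\overline Z,\qquad |Z|_m=m^{\dim Z}\deg Z .
\]

\begin{lemma}\label{lem:bezout}
Let $I$ be an ideal generated by functions of degree at most $m$. For a component $Z$ of its zero set, let $l(Z)$ be the length of $\calO_{Y,Z}/I$.
\begin{enumerate}[(i)]
\item If $Z_i$ are the components of the zero set of $I$ on a subvariety $Z$, then $\sum_i|Z_i|_m\leq|Z|_m$.
\item We have $\sum_Z l(Z)|Z|_m\ll m^{\dim Y}$.
\item Suppose that a set of vector fields has rank at least $c$ in the normal bundle of a component $Z$, and that all words of length at most $j$ in these fields carry $I$ into the ideal of $Z$. Then $l(Z)\geq\binom{j+c}{c}$.
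\end{enumerate}
\end{lemma}

\begin{proof}
Since $\calH$ is nef, the divisor cut on $Z$ by a non-zero function of degree at most $m$ has degree at most $m\deg Z$. Iterating gives (i). For (ii), fix a codimension $e$, and intersect $Y$ successively with $e$ general linear combinations of the generators. At each stage keep only the components containing some $Z$ of codimension $e$. These functions form a regular sequence at each such $Z$, which therefore occurs in the resulting cycle with multiplicity at least $l(Z)$.

For (iii), cf.\ \cite{Wus}, let $\mathfrak p$ be the maximal ideal of $\calO_{Y,Z}$. Let $\mathfrak q\supset I$ be the ideal of functions that all words of length at most $j$ carry into $\mathfrak p$. Choose $f_1,\dots,f_c\in\mathfrak p$, and $\calO_{Y,Z}$-combinations $\partial_1,\dots,\partial_c$ of the fields, with $\partial_af_b\equiv\delta_{ab}\bmod\mathfrak p$. Applying monomials in the $\partial_a$ shows that, for $i\leq j$, the monomials of degree $i$ in the $f_a$ are linearly independent in $(\mathfrak p^i+\mathfrak q)/(\mathfrak p^{i+1}+\mathfrak q)$.
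\end{proof}

\subsection{Philippon's criterion}

We need only the following special case.

\begin{proposition}[{\cite[Th\'eor\`eme 2.11]{Phi}}]\label{prop:criterion}
Let $\theta\in\bbC^e$ and $b,\kappa>0$. Suppose that for each large $u$ in an increasing geometric progression, there is a finite family of polynomials in $e$ variables with integer coefficients such that
\begin{enumerate}[(i)]
\item their degrees are $O(u^b)$ and their logarithmic heights are $O(u^b\log u)$;
\item their absolute values at $\theta$ are at most $\exp(-u^{b+\kappa})$; and
\item they have no common zero within distance $\exp(-u^b)$ of $\theta$.
\end{enumerate}
Then $\trdeg_\bbQ\bbQ(\theta)\geq\kappa/b$. \qed
\end{proposition}

\section{Description of the data}

\subsection{The ambient Shimura variety}

Let $T,w_0,C$ be as in Theorem \ref{thm:main}, and scale $w_0$ so that it lies in $\calT_x$. Fix a small $\eta>0$ and an integer $\rho>1800N(N+1)/\eta$, and set
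\begin{equation}
b=1+N/r-\eta,\qquad \kappa=N-(2r+1)\eta,\qquad c_0=N(\rho+N).
\end{equation}
Next, fix an integer $h$ that is large in terms of $N,\eta,\rho$. We write $O_*(1)$ for a quantity bounded in terms of $N$ and $\rho$ alone. All other implied constants may depend on every choice made in this section. Let
\[
T'=T\oplus\bbQ^r,\qquad V=T'\oplus\bbQ^R,\qquad \dim V=N+r+R=2h,
\]
with lattices $T'_\bbZ=T_\bbZ\oplus\bbZ^r$ and $\Lambda=T'_\bbZ\oplus\bbZ^R$. We use the notation of Section \ref{sec:Sh}, taking $w_0\in\calD$, and for $K$ the principal congruence subgroup of level $3$.

Let $B$ be the complement of the zero section in $\omega$, and let $\calY$ be the total space of $\Hom(C,\calV)$ over $B$. Thus
\begin{equation}
\calY(\bbC)=G(\bbQ)^+\big\backslash\big(\widetilde\calY\times G(\bbA_f)/K\big),\qquad \widetilde\calY=\calD\times\Hom(C,V_\bbC).
\end{equation}
We write its points as $[w,y,g]$, and fix representatives $g_i$ for $G(\bbQ)^+\backslash G(\bbA_f)/K$. The base $B$ has dimension $d=2h-1$, and the fibres have dimension $n=2hr$. The connection defines the \emph{horizontal foliation}, on whose leaves $y$ is constant.

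Let $\iota\colon C\to T$ be the inclusion, and let $\beta\colon C\to\bbQ^r$ carry $C_\bbZ=C\cap T_\bbZ$ onto $\bbZ^r$. The point of interest is
\begin{equation}
p=[w_0,y_0,1],\qquad y_0=\iota+\beta .
\end{equation}
Let $\calY_T$ be the analogue of $\calY$ for the space $T$, at a sufficiently small level. By (S1), the rule $[w,\alpha,g]\mapsto[w,\alpha+\beta,g]$ defines a morphism $\calY_T\to\calY$ over $\bbQ$. It sends $p_T=[w_0,\iota,1]$ to $p$, and the residue field of $p_T$ has the same algebraic closure as $F_C$.

\subsection{Functions and vector fields}\label{sec:functions}

The map $(w,y)\mapsto(w^{-1},y\otimes w^{-1})$ identifies $\calY$ with an open subset of the vector bundle $\overline\omega^{-1}\oplus(\overline\calV\otimes\overline\omega^{-1})^r$. On the projective completion of this bundle, $\calH=\calO(1)$ is nef by (S2). We use $\calH$, with the section that vanishes at infinity, to define degrees as in Section \ref{sec:deg}. On a fibre of $\calY\to B$ this is the usual degree.

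Call a function on $\calY$ \emph{cuspidal} if it is a finite sum of sections of bundles $\mathrm{Sym}^j(\overline\calV{}^r)\otimes\overline\omega^a$, with $a\geq j$, that vanish on the boundary. Such a function has finite degree. The tangent space to $\calD$ at $w$ is $w^\perp\subset V_\bbC$, so a vector field on $B$ is a section of $\calV$, and we define cuspidal vector fields in the same way. Cuspidal sections have bounded Hodge norm. Hence, on any compact subset of $\widetilde\calY$, the translates of a cuspidal function or vector field by $G(\bbR)^+$ are uniformly bounded.

By (S2), finitely many affine open sets $\{f\neq0\}$ cover $\calY$, where each $f$ is a cusp form over $\bbQ$. Any function on such a set, or vector field on its image in $B$, becomes cuspidal after multiplication by a power of $f$. We may therefore fix
\begin{enumerate}[(a)]
\item cuspidal functions $x_1,\dots,x_M$ over $\bbQ$, including the forms $f$, such that $\bbQ[x_1,\dots,x_M][1/f]$ is the coordinate ring of $\{f\neq0\}$ for each $f$; and
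\item finitely many cuspidal vector fields over $\bbQ$ that span the tangent space at every point of $B$, and whose horizontal lifts preserve $\bbQ[x_1,\dots,x_M]$.
\end{enumerate}
A \emph{derivative of order $j$} will mean a word of length $j$ in these lifts. The $x_i$ embed $\calY$, so every subvariety has degree at least one.

Since $w_0\notin C_\bbC$, the vector $w_0$ and a basis of $C$ are linearly independent. The $G(\bbC)$-orbits of the points near $(w_0,y_0)$ are therefore the level sets of the Gram matrix of $r+1$ independent vectors, and have dimension
\begin{equation}
D=2h(r+1)-(r+1)(r+2)/2 .
\end{equation}
Fix $\bbZ$-linear combinations $t_1,\dots,t_D$ of the $x_i$ that are local coordinates on the orbit at each of the points $[w_0,y_0,g_i]$. They have the same property at all nearby points.

\subsection{Hecke correspondences}\label{sec:Hecke}

Fix a prime $\ell$, large in terms of $h$, at which $V$ is split and $\Lambda$ is self-dual. For $g\in G(\bbA_f)$, let $\Lambda_g=V\cap g\widehat\Lambda$. For an integer $v\geq1$, let
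\[
\Omega(v)=\{g\in G(\bbA_f)\mid v\Lambda\subset\Lambda_g\subset v^{-1}\Lambda\}.
\]
The Cartan decomposition at $\ell$ gives $\Omega(v)\Omega(\ell)=\Omega(v\ell)$.

A compact $K$-bi-invariant set $\Omega$ defines a correspondence $\pi_1,\pi_2\colon\calY_\Omega\to\calY$ over $\bbQ$. It sends $q=[w,y,g]$ to the set $q\Omega=\{[w,y,gg']\mid g'\in\Omega\}$. Both projections are finite \'etale and preserve the horizontal foliation. By (S2), we have $\pi_1^*\calH=\pi_2^*\calH$ on a suitable compactification.

Choose finitely many cuspidal functions $\mu_i$ on $\calY_\Omega$, defined over $\bbQ$, that generate $\pi_{1*}\calO$ as an $\calO_\calY$-module. We define the \emph{$\Omega$-traces} of a function $f$ to be
\begin{equation}
\Tr_{\pi_1}(\mu_i\cdot\pi_2^*f).
\end{equation}
Their degrees exceed that of $f$ by a constant depending only on $\Omega$. The trace pairing is perfect, so \'etale locally they generate the same ideal as the branches of $f\circ\pi_2\circ\pi_1^{-1}$. In particular, they all vanish at $q$ if and only if $f$ vanishes on $q\Omega$.

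\section{Hecke orbits and auxiliary functions}

\subsection{Expansion}

We say that self-dual lattices $L,L'\subset V_{\bbQ_\ell}$ are \emph{neighbours} if $L$ has a hyperbolic basis $e_1,\dots,e_h,f_1,\dots,f_h$ such that the vectors $\ell^{-1}e_i$ and $\ell f_i$ span $L'$. The lattice $L$ defines a supremum norm $\|\cdot\|_L$ on each exterior power of $V\otimes\Qbar_\ell$. The following inequality is modelled on those of Eskin, Margulis and Mozes \cite{EMM}.

\begin{lemma}\label{lem:contract}
Let $\xi\in\wedge^e(V\otimes\Qbar_\ell)$ be non-zero and decomposable, with $\min(e,2h-e)\geq s\geq1$. The average of $\|\xi\|_{L'}^{-h/80}$ over the neighbours $L'$ of $L$ is at most $\ell^{-sh/200}\|\xi\|_L^{-h/80}$.
\end{lemma}

\begin{proof}
The Hodge star preserves decomposability and all of these norms, so we may assume that $e\leq h$, and also that $\|\xi\|_L=1$. Then $\xi$ reduces to an $e$-dimensional subspace $U\subset L\otimes\overline\bbF_\ell$. As $L'$ varies, the span $U'$ of the $e_i$ modulo $\ell$ is equidistributed among the maximal isotropic subspaces of $L/\ell L$.

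If $\dim(U\cap U')=j$, then $\xi$ has a unit Pl\"ucker coordinate involving $j$ of the $e_i$ and $e-j$ of the $f_i$. Hence $\|\xi\|_{L'}\geq\ell^{e-2j}$. Counting the choices of $U\cap U'$, and then of $U'$, shows that this condition has codimension at least
\[
\binom h2-\binom{h-j}2-j(e-j)=\frac{j(2h-2e+j-1)}2 .
\]
For $j\geq e/4$ this is at least $eh/40$. The locus has degree bounded in terms of $h$, so it contains a proportion $O(\ell^{-eh/40})$ of the $U'$. The average is therefore at most $\ell^{-eh/160}+O(\ell^{-eh/40+eh/80})$, with a constant depending only on $h$. This suffices, as $\ell$ is large.
\end{proof}

The neighbour relation defines a symmetric Hecke correspondence $\pi_1,\pi_2$ contained in $\Omega(\ell)$, of degree $\nu$ say. The \emph{neighbours} of a subvariety $Z\subset\calY$ are the images under $\pi_2$ of the components of $\pi_1^{-1}(Z)$.

Write $Z$ as the image of an irreducible component $\widetilde Z\times\{gK\}$ of its preimage in $\widetilde\calY\times G(\bbA_f)/K$, and let $\Delta\subset G(\bbQ)^+$ be the stabilizer of $\widetilde Z$. The images $Z_{g'}$ of the sets $\widetilde Z\times\{g'K\}$ are the Hecke translates of $Z$. We have $Z_{g'}=Z_{g''}$ if and only if $g''\in\Delta g'K$.

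\begin{definition}
The subvariety $Z$ is \emph{$s$-split} if, for some finite extension $F/\bbQ_\ell$, there is a $\Delta$-invariant probability measure of compact support on the space of decompositions $V_F=U\oplus U'$ with $\dim U,\dim U'\geq s$.
\end{definition}

\begin{proposition}\label{prop:expand}
Let $\calA$ be a finite set of $s$-split subvarieties, and let $\calA'$ be the set of all their neighbours. Then
\begin{equation}
\sum_{Z\in\calA'}\deg Z\ \geq\ \ell^{sh/100}\sum_{Z\in\calA}\deg Z .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\calA$ consists of translates $Z_g$ of a single subvariety. Given a decomposition $U\oplus U'$, choose generators $\xi,\xi'$ of the top exterior powers such that $\xi\wedge\xi'$ is a fixed volume element. Let $f(g)$ be the integral, against the invariant measure, of
\[
\big(\|\xi\|_{L}\,\|\xi'\|_{L}\big)^{-h/160},\qquad L=\Lambda_g\otimes\bbZ_\ell .
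\]
This positive function is left $\Delta$-invariant, so it depends only on $Z_g$. By Lemma \ref{lem:contract} and the Cauchy--Schwarz inequality, its average over the neighbours of $g$ is at most $\ell^{-sh/200}f(g)$.

Let $a(Z,Z')$ be the total degree of the components of $\pi_1^{-1}(Z)$ that map onto $Z'$. This is symmetric in $Z$ and $Z'$, because $\pi_1^*\calH=\pi_2^*\calH$. Moreover, $a(Z_g,Z')/\deg Z_g$ is the number of neighbours $g'$ of $g$ with $Z_{g'}=Z'$. Summing over $Z\in\calA$ and $Z'\in\calA'$, we find
\begin{align*}
\Big(\nu\sum_{\calA}\deg Z\Big)^2=\Big(\sum a(Z,Z')\Big)^2
&\leq\sum a(Z,Z')\frac{f(Z')}{f(Z)}\cdot\sum a(Z,Z')\frac{f(Z)}{f(Z')}\\
&\leq \nu^2\,\ell^{-sh/100}\sum_{\calA}\deg Z\cdot\sum_{\calA'}\deg Z' . \qedhere
\end{align*}
\end{proof}

Next we describe the subvarieties to which this does not apply. The argument is in the spirit of the characterization of Hecke-stable subvarieties in \cite{EY}.

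\begin{lemma}\label{lem:dichotomy}
Suppose that the image of $Z$ in $\calM$ has dimension at least $\rho$, and that $Z$ is not $\rho$-split. Then there is a $\Delta$-stable subspace $W\subset V$, of signature $(*,2)$ and codimension less than $\rho$, such that $\widetilde Z$ lies over $\calD\cap W_\bbC$ and is stable under $\SO(W_\bbR)^+$.
\end{lemma}

\begin{proof}
Apply (S3) to the smooth locus of $Z$. The group $\Delta$ preserves $W$ and normalizes $E$, so it permutes the eigenspaces of $E$ on $W$. Each of these has dimension greater than $\rho$. If $E\neq\bbQ$ or $\dim W^\perp\geq\rho$, take one eigenspace for $U$, and the sum of $W^\perp$ and the others for $U'$. This decomposition has a finite $\Delta$-orbit, so $Z$ would be $\rho$-split.

Thus $E=\bbQ$ and $\dim W^\perp<\rho$, and the monodromy group $\Gamma=\Delta\cap gKg^{-1}$ is Zariski dense in $\SO(W)$. The Lie algebra of the closure of $\Delta$ in $\mathrm O(W_\bbR)\times\mathrm O(W^\perp_\bbR)$ is normalized by $\Gamma$. So it either contains $\mathfrak{so}(W_\bbR)$, which proves the lemma, or lies in $\mathfrak{so}(W_\bbR^\perp)$.

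In the latter case the image of $\Delta$ in $\mathrm O(W_\bbR)$ is discrete, since $\mathrm O(W^\perp_\bbR)$ is compact. It preserves the closure of the image of $\widetilde Z$ in $\calD/\bbC^\times$, on which $\Gamma$ has finite covolume by (S2). It therefore contains $\Gamma$ with finite index, and has compact closure in $\mathrm O(W_{\bbQ_\ell})$. Choose a non-degenerate subspace $U\subset W$ of dimension $\rho$. Averaging the decomposition $U\oplus U^\perp$ over this compact group shows that $Z$ is $\rho$-split, a contradiction.
\end{proof}

\subsection{Many translates of a special cycle}

Let $Q$ be the Gram matrix of a basis of $T'_\bbZ$, and put $N'=N+r$. Fix a large integer $q$. From now on $u$ runs through the integers $q|\det Q|\,\ell^j$, and implied constants do not depend on it. Let $\mathcal X(u)$ be the set of integral $R\times N'$ matrices $X$ with
\begin{equation}\label{eqn:gram}
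X^tX=u^2\big(2q^{-1}I-q^{-2}Q^{-1}\big).
\end{equation}
Each such $X$ defines an isometric embedding
\[
\varphi_X\colon T'\to V,\qquad \varphi_X(c)=\big(c-q^{-1}Q^{-1}c,\ u^{-1}Xc\big).
\]
It satisfies $u\varphi_X(T'_\bbZ)\subset\Lambda$, and lies within $O(q^{-1/2})$ of the inclusion.

\begin{lemma}\label{lem:embeddings}
\begin{enumerate}[(i)]
\item We have $\#\mathcal X(u)\gg u^{2h(N+r)-O_*(1)}$.
\item There is an integer $c_1$, independent of $u$, such that each $\varphi_X$ extends to an element of $G(\bbQ)^+\cap\Omega(c_1u)$.
\item For $w\in\calD\cap T_\bbC$ near $w_0$, there are functions on $B$ of degree $O(u^N)$ whose common zero set has every $[\varphi_Xw,1]$ as an isolated point.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose all but $2N'(N'+1)$ rows of $X$ freely, with entries bounded by a small multiple of $u$. What remains of the right hand side of \eqref{eqn:gram} is a diagonally dominant integral matrix. As a quadratic form, it is a non-negative integral combination of $N'(N'+1)/2$ squares $z_i^2$ and $(z_i\pm z_j)^2$. Writing each coefficient as a sum of four squares gives the remaining rows.

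(ii) Extend $\varphi_X$ to $\gamma\in\mathrm O(V)$ by Witt's theorem. Put $L=\gamma^{-1}\Lambda$, $L_+=L\cap\bbQ^R$ and $e=u|\det Q|$. As $L$ is integral and contains $uT'_\bbZ$, its projection to $T'$ lies in $e^{-1}T'_\bbZ$. Since $L_+^\vee$ is the projection of $L^\vee$ to $\bbQ^R$, it follows that $e^2L_+^\vee\subset L_+$.

At each prime $\varpi$, multiply the $\varpi^j$-modular Jordan component of $L_+$ by $\varpi^{-\lfloor j/2\rfloor}$. We obtain an integral definite lattice $L_1$ with $eL_1\subset L_+$. Its determinant is bounded, because the primes dividing $u$ are fixed. There are finitely many isometry classes of such lattices. So, after composing $\gamma$ with an isometry of $\bbQ^R$, we may assume that $\det\gamma=1$ and that $L_1$ contains a fixed multiple of $\bbZ^R$. Then $L$ contains a fixed multiple of $u\Lambda$, and the other inclusion follows by duality. Finally, $\gamma$ preserves $\calD$ because $\gamma w_0$ is close to $w_0$.

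(iii) Each coordinate of $\varphi_Xw\in V_\bbC$ takes $O(u^N)$ values. Enlarge these sets of values to sets $S_i$ of a common cardinality $A\asymp u^N$, still close to the coordinates of $w_0$. On $V_\bbC$, consider the plurisubharmonic function
\[
\psi(z)=\max_i\sum_{s\in S_i}\log|z_i-s| .
\]
Choose functions $\zeta=(\zeta_1,\dots,\zeta_d)$ of finite degree on $B$ that identify a neighbourhood of $[w_0,1]$ with the ball $|\zeta|<5$, centred at that point. As $q$ is large, we have $|\psi|\ll A$ on $2\leq|\zeta|\leq4$.

For a large constant $c$, we may therefore glue $\psi$ to $cA\log(|\zeta|/3)$ by taking their maximum on this shell. The result is a plurisubharmonic function $\psi'$ on $\bbC^d$ with finitely many poles, and $e^{-2d\psi'}$ is not integrable near any $\varphi_Xw$. Let $\zeta_0$ be any point that is not a pole. The H\"ormander--Bombieri--Skoda theorem \cite[VIII, \S 7]{Dem} gives an entire function $f$ with $f(\zeta_0)=1$ and
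\[
\int|f|^2e^{-2d\psi'}(1+|\zeta|^2)^{-d-1}<\infty .
\]
Such an $f$ is a polynomial of degree $O(A)$ that vanishes at every $\varphi_Xw$.
\end{proof}

\subsection{The zero estimate}

Let $k$ be the least integer with $\ell^k\geq u^{\eta/3}$, and set
\begin{equation}
m=\lceil u^b\rceil,\qquad v=c_1u\,\ell^{2k}.
\end{equation}
For large $u$ we have $v\leq u^{1+\eta}$ and $2u+1\leq m\leq u^{N+1}$.

\begin{proposition}\label{prop:zero}
Let $u$ be large, and let $P$ be a non-zero polynomial of degree at most $m$ in $t_1,\dots,t_D$. Let $p'=[w,\alpha+\beta,1]$, where $w\in\calD\cap T_\bbC$ and $\alpha\in\Hom(C,T_\bbC)$ lie within $e^{-u}$ of $w_0$ and $\iota$. Then some derivative of $P$ of order at most $(d+n)m$ is non-zero at some point of $p'\Omega(v)$.
\end{proposition}

We first fix notation for the proof. Put $y=\alpha+\beta$. By \eqref{eqn:D}, for any fixed $A$ and all large $u$,
\begin{equation}\label{eqn:norel}
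(w,c)\neq0\qquad\text{for all }c\in T_\bbZ\text{ with }0<\|c\|\leq u^A .
\end{equation}
Let $\Sigma$ be the set of points $[\varphi_Xw,\varphi_Xy,1]$ for $X\in\mathcal X(u)$. It lies in $p'\Omega(c_1u)$, by Lemma \ref{lem:embeddings}(ii). For $0\leq j\leq2k$, let $Y_j$ be the set of points $p''\in\calY$ such that $P$ vanishes on $p''\Omega(\ell^j)$, where for $j=0$ we only require that $P(p'')=0$. These sets decrease with $j$. They are cut out by iterated $\Omega(\ell)$-traces of $P$, whose degrees are at most some $m'=O(m)$.

\begin{lemma}\label{lem:chain}
Let $S\subset\calY(\bbC)$, and let $j_1$ be $k$ or $2k$. Let $\mathcal C$ be a class of subvarieties that is closed under passing to neighbours and to larger subvarieties. For $j_1-k\leq j\leq j_1$, let $\calA_j$ be the set of components of $Y_j$ that belong to $\mathcal C$ and meet $S\Omega(\ell^{j_1-j})$. Suppose that all of these are $s$-split, and that $\calA_{j_1}$ has a member of codimension $c$. Then $u^{\eta sh/900}\ll m^c$.
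\end{lemma}

\begin{proof}
Put $\lambda=\ell^{sh/100}$ and $\Phi_j=\sum_{Z\in\calA_j}|Z|_{\lambda m'}$. Each member of $\calA_{j+1}$ lies in a member of $\calA_j$. So Lemma \ref{lem:bezout}(i) gives $\Phi_{j+1}\leq\Phi_j\ll m^{d+n}$.

By the same lemma, the members of $\calA_{j+1}$ that lie properly inside a member of $\calA_{j-1}$ contribute at most $\lambda^{-1}\Phi_{j-1}$ to $\Phi_{j+1}$. Let $Z$ be any other member, so that $Z$ is a component of $Y_{j-1}$. A neighbour $Z'$ of $Z$ lies in $Y_j$. If it lay in a larger subvariety $Z''$ of $Y_j$, then $Z$ would lie properly inside a neighbour of $Z''$. That neighbour is contained in $Y_{j-1}$, which is impossible. Hence $Z'\in\calA_j$.

By Proposition \ref{prop:expand}, applied in each dimension, these remaining members contribute at most $\lambda^{-1}\Phi_j$. Thus $\Phi_{j+1}\leq2\lambda^{-1}\Phi_{j-1}\leq\lambda^{-2/3}\Phi_{j-1}$, and
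\[
m^{d+n-c}\ll\Phi_{j_1}\ll\lambda^{-k/3}m^{d+n}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
When a subvariety $Z$ contains a point $[w,y,g]$, we choose its lift $\widetilde Z$ to contain $(w,y)$.

\smallskip
\emph{Step 1: no component of $Y_k$ of codimension at most $c_0$ meets the Hecke orbit of $p'$.}
Let $Z\subset Y_0$ be a subvariety of codimension at most $c_0$ that meets the orbit. We claim that $Z$ is $1$-split. If not, Lemma \ref{lem:dichotomy} applies, and we must have $W=V$. Then $\widetilde Z$ is stable under $G(\bbR)^+$, so it contains the germ at $(w,y)$ of the $G(\bbC)$-orbit. Moreover, $Z$ is the image of $\widetilde Z\times\{g_iK\}$ for some $i$. But $P$ cannot vanish on this germ, on which $t_1,\dots,t_D$ are coordinates. This proves the claim.

If Step 1 failed, Lemma \ref{lem:chain} would now give $u^{\eta h/900}\ll u^{(N+1)c_0}$. This is false, as $h$ is large.

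\smallskip
\emph{Step 2: every component of $Y_{2k}$ that meets $\Sigma$ has image of dimension less than $\rho$ in $\calM$.}
Let $Z$ be a component of $Y_j$, with $k\leq j\leq2k$, whose image has dimension at least $\rho$. Suppose that it contains a point $[w,y,g]$ with $g\in\Omega(v)$. We claim that $Z$ is $\rho$-split. If not, let $W$ be as in Lemma \ref{lem:dichotomy}.

Then $Z$ dominates the special cycle defined by $W$, of dimension $e$ say. Cut $Z$ with $e$ general sections of the very ample power of $\omega$. The number of components obtained is at least the $\omega$-degree of that cycle. So (S4) and Lemma \ref{lem:bezout}(i) give
\[
|\det(W\cap\Lambda_g)|\ll\deg Z\leq u^{O(1)} .
\]
The positive definite integral lattice $W^\perp\cap\Lambda_g$ has comparable determinant, so it is spanned by vectors of norm $u^{O(1)}$. These are orthogonal to $w$ and $\overline w$, so their Euclidean lengths are also $u^{O(1)}$. They lie in $v^{-1}\Lambda$, and so by \eqref{eqn:norel} their projections to $T$ vanish. Therefore $T\subset W$.

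It follows that $w$ and the projections to $W_\bbC$ of a basis of $y(C)$ are linearly independent. The $\SO(W_\bbC)$-orbit of $(w,y)$ thus has dimension $(r+1)\dim W-(r+1)(r+2)/2$. Its germ lies in $\widetilde Z$, so $Z$ has codimension at most $c_0$. This contradicts Step 1, and proves the claim.

If Step 2 failed, Lemma \ref{lem:chain} would now give $u^{\eta\rho h/900}\ll m^{d+n}\leq u^{2hN(N+1)}$. This contradicts the choice of $\rho$.

\smallskip
\emph{Step 3: multiplicities.}
Suppose that the proposition is false. For $0\leq i\leq d+n$, let $I_i$ be generated by the $2k$-fold $\Omega(\ell)$-traces of the derivatives of $P$ of order at most $im$. These generators have degree $O(m)$. The zero sets of the $I_i$ decrease, contain $\Sigma$, and lie in $Y_{2k}$. By the local description of traces in Section \ref{sec:Hecke}, derivatives of order at most $m$ carry $I_i$ into $I_{i+1}$.

At each point of $\Sigma$, two consecutive zero sets have the same local dimension. The point therefore lies on a subvariety $Z$ that is a component of both. By Step 2, the image of $Z$ in $B$ has dimension at most $\rho$. So the horizontal foliation has rank at least $d-\rho$ in the normal bundle of $Z$. By Lemma \ref{lem:bezout}(ii) and (iii), we have covered $\Sigma$ by subvarieties with
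\begin{equation}
\sum|Z|_m\ll m^{n+\rho}.
\end{equation}

\emph{Step 4: counting.}
If one of these subvarieties does not lie in a fibre of $\calY\to B$, then some function from Lemma \ref{lem:embeddings}(iii) does not vanish identically on it. Replace it by those components of the resulting divisor that meet $\Sigma$. Their images in $B$ have smaller dimension. After at most $\rho$ rounds, $\Sigma$ is covered by subvarieties of fibres, with $\sum|Z|_m\ll m^{n+\rho}u^{N\rho}$.

By \eqref{eqn:norel}, the point $\varphi_Xw$ determines the restriction of $X$ to $T$. The remaining entries of $X$ are integers of absolute value at most $u$, and they are affine coordinates of $\varphi_Xy$. Hence $\#\Sigma=\#\mathcal X(u)$, and the part of $\Sigma$ in any fibre lies in a grid of side $2u+1$. A subvariety $Z$ contains at most $(2u+1)^{\dim Z}\deg Z\leq|Z|_m$ points of such a grid. We conclude that
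\[
u^{2h(N+r)-O_*(1)}\ll\#\Sigma\ll m^{n+\rho}u^{N\rho}\ll u^{2h(N+r-r\eta)+O_*(1)} .
\]
This is false, as $h$ is large.
\end{proof}

\subsection{The auxiliary function}

Fix holomorphic coordinates on $\calD$ centred at $w_0$, defined beyond the closed polydisc $\mathbb D(3)$ of radius $3$. A \emph{plaque} is a map
\[
\mathbb D(3)\to\calY,\qquad w\mapsto[\sigma w,y,g_i],
\]
where $\sigma\in G(\bbR)^+$ and $\sigma^{-1}y$ lies in a fixed large compact set. By Section \ref{sec:functions}, the functions $t_i$ and our vector fields are uniformly bounded on all plaques.

\begin{lemma}\label{lem:plaques}
The set $p\Omega(v)$ is covered by the images of $\mathbb D(1/2)$ under $O(v^n(\log v)^2)$ plaques.
\end{lemma}

\begin{proof}
A point of $p\Omega(v)$ has the form $[\gamma w_0,\gamma y_0,g_i]$, with $\gamma\in G(\bbQ)^+$ and $v\Lambda\subset\gamma^{-1}\Lambda_{g_i}\subset v^{-1}\Lambda$. By reduction theory \cite{Bor}, we may assume that $\gamma\in\delta a\Xi$. Here $\delta$ lies in a fixed finite subset of $G(\bbQ)$, the set $\Xi$ is compact, and
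\[
a=\mathrm{diag}(2^j,2^{j'},1,\dots,1,2^{-j'},2^{-j}),\qquad j,j'\in\bbZ,
\]
in a fixed rational basis. The non-zero vectors of $a^{-1}\delta^{-1}\Lambda_{g_i}$ have length $\gg1/v$, so $2^{|j|},2^{|j'|}\ll v$. There are thus $O((\log v)^2)$ choices for $a$.

Given $\delta$ and $a$, the element $\delta^{-1}\gamma y_0$ lies in $v^{-1}$ times a fixed lattice. It also lies in a box of bounded volume whose sides are $\gg1/v$. So there are $O(v^n)$ choices for $\gamma y_0$. Finally, the points $\gamma w_0$ with $\gamma\in\delta a\Xi$ are covered by boundedly many sets $\sigma\mathbb D(1/2)$ with $\sigma\in\delta a\Xi$.
\end{proof}

We now apply the box principle, in the manner of Waldschmidt \cite[\S 4]{Wal}.

\begin{proposition}\label{prop:aux}
For large $u$, there is a non-zero $P\in\bbZ[t_1,\dots,t_D]$, of degree at most $m$ and with coefficients bounded by $e^m$, whose derivatives of order at most $(d+n)m$ are all bounded by $\exp(-2u^{b+\kappa})$ on $p\Omega(v)$.
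\end{proposition}

\begin{proof}
Let $J=\lceil3u^{b+\kappa}\rceil$, and let $\Pi\leq u^{n(1+\eta)+1}$ be the number of plaques in Lemma \ref{lem:plaques}. Consider the polynomials of degree at most $m$ with integer coefficients in $[0,e^m]$. The logarithm of their number is $\gg m^{D+1}$, and each is bounded by $e^{O(m)}$ on every plaque. Record their Taylor coefficients of order less than $J$ on the $\Pi$ plaques, to within $e^{-J}$. The logarithm of the number of possible records is $O(\Pi J^{d+1})$. Now
\[
b(D+1)-n(1+\eta)-1-(b+\kappa)(d+1)=2h\eta-O_*(1)>0,
\]
so two of the polynomials have the same record. Let $P$ be their difference.

By Cauchy's inequalities on $\mathbb D(3)$, the terms of order at least $J$ contribute at most $e^{-J+O(m)}$ on $\mathbb D(1)$. Hence $|P|\leq e^{-J+O(m)}$ on $\mathbb D(1)$, for each of the plaques. Applying Cauchy's inequalities once for each vector field, we find that a derivative of order $O(m)$ is at most $e^{-J+O(m\log m)}$ on $\mathbb D(1/2)$.
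\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $v=v_0\ell^L$, where $v_0=c_1q|\det Q|$ and $L=O(\log u)$. Let $P$ be as in Proposition \ref{prop:aux}. Take its derivatives of order at most $(d+n)m$, then their $L$-fold $\Omega(\ell)$-traces, and finally the $\Omega(v_0)$-traces of these. We obtain a finite family $\mathcal F$ of functions on $\calY$, defined over $\bbQ$ and of degree $O(m)$.

The value at $p$ of any $f\in\mathcal F$ is a sum of $e^{O(L)}$ terms. Each is the value of a derivative of $P$ at a point of $p\Omega(v)$, multiplied by $L+1$ bounded values of the $\mu_i$. Hence
\begin{equation}\label{eqn:small}
|f(p)|\leq u^{O(1)}\exp(-2u^{b+\kappa}).
\end{equation}
By Proposition \ref{prop:zero}, no point $p'$ of the kind considered there is a common zero of $\mathcal F$.

We next bound heights. Fix an adelic metric on $\calH$, given by a model at the finite places, and use it to take supremum norms at each place $\wp$ of $\bbQ$. Below, $c_\wp\geq1$ denotes a constant that is independent of $u$, and equals $1$ outside a fixed finite set of places. The derivatives of $P$ are polynomials of degree $O(m)$ in the $x_i$, with coefficients of $\wp$-adic absolute value at most $c_\wp^{m\log u}$. The two pullbacks of the metric to a fixed compactified correspondence differ by a factor of at most $c_\wp$. So each of the $L+1$ traces multiplies norms by at most $c_\wp^m$. Every $f\in\mathcal F$ therefore has norm at most $c_\wp^{m\log u}$.

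Let $U$ be an affine open subset of the $\bbQ$-Zariski closure of $p_T$ in $\calY_T$. It has dimension $\delta=\trdeg_\bbQ F_C$, and $p_T$ lies over its generic point. Choose a finite map $\tau\colon U\to\bbA^\delta_\bbQ$, and an element $\vartheta\in\calO(U)$ generating the function field over $\bbQ(\tau)$, of degree $e$ say. On the preimage of the unit polydisc, the section $1$ of $\calH$ has norm at least $c_\wp^{-1}$. On $U(\bbC)$, the inverse of its norm grows at most polynomially in $\tau$. So for $f\in\mathcal F$ and $j<e$, the polynomial $\Tr(f\vartheta^j)\in\bbQ[\tau]$ has degree $O(m)$, and coefficients bounded by $c_\wp^{m\log u}$.

By Cramer's rule, the product of $f|_U$ with the discriminant of $\vartheta$ is a polynomial in $(\tau,\vartheta)$ satisfying bounds of the same form. Clear denominators, and add the minimal equation of $\vartheta$ to the family. The discriminant does not vanish at $p_T$, so $(\tau,\vartheta)$ identifies $U$, near $p_T$, with the hypersurface defined by this equation.

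By \eqref{eqn:small} and Proposition \ref{prop:zero}, and because $b>1$, the resulting polynomials satisfy the hypotheses of Proposition \ref{prop:criterion} at $\theta=(\tau,\vartheta)(p_T)$. Thus
\[
\delta\ \geq\ \frac{N-(2r+1)\eta}{1+N/r-\eta},
\]
and letting $\eta\to0$ gives the first inequality. For the second, take $r=N-1$. Then $\delta\geq N(N-1)/(2N-1)>(N-1)/2$, and $\delta$ is an integer.
\end{proof}

\section{Examples}

\subsection{Zero-dimensional Shimura varieties}

Let $E$ be a CM field of degree $N\geq4$. Let $\xi$ be an element of its real subfield that is negative at exactly one place, and take $T=E$ with the form $\mathrm{tr}_{E/\bbQ}(\xi c\overline{c'})$, as in \cite[\S 5.2]{San}. Choose eigenvectors $e_\sigma\in T\otimes\Qbar$ for the action of $E$, and let $w_0$ be one of the two lying over the negative place. Then \eqref{eqn:D} holds.

The point $x$ lies on the zero-dimensional Shimura variety attached to the norm one torus of $E$. It is therefore algebraic, and $E$ acts on $\calT_x\otimes\Qbar$. So this space has a basis of the form $\theta_\sigma e_\sigma$, and the quadratic form shows that each $\theta_\sigma\theta_{\overline\sigma}$ is algebraic. Hence $\trdeg_\bbQ F_T\leq N/2$, and Theorem \ref{thm:main} is an equality in this case.

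\subsection{Modular functions at algebraic points}

Suppose that $T=\bbQ e\oplus T_1\oplus\bbQ e'$, where $e,e'$ is a hyperbolic pair orthogonal to $T_1$; such a decomposition exists whenever $N\geq5$. The formula $w(z)=e+z-\frac12(z,z)e'$ realizes the symmetric domain as a tube domain in $T_{1,\bbC}$. Partial derivatives are taken with respect to a basis of $T_1$. In these coordinates, the theorem becomes a statement of Lindemann--Weierstrass type.

\begin{theorem}
Let $z$ be a point of the tube domain with algebraic coordinates, such that $w(z)$ is orthogonal to no non-zero element of $T$. Let $f_1,\dots,f_{N-2}$ be modular functions of neat level, defined over $\Qbar$, that are local coordinates at $z$. Then at least $N/2$ of the numbers
\[
f_i(z),\qquad \frac{\partial f_i}{\partial z_j}(z),\qquad\frac{\partial^2f_i}{\partial z_j\partial z_k}(z)
\]
are algebraically independent.
\end{theorem}

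\begin{proof}
Let $F$ be the algebraic closure of the field that these numbers generate. It contains $\bbQ(x)$. Choose a local generator $s=\lambda w$ of $\omega$ defined over $\Qbar$. The sections $s_i=\partial s/\partial f_i$ of $\calT$ are also defined over $\Qbar$, and together with $s$ they span $w^\perp$. The functions
\[
(s_i,s_j)=\lambda^2\,(\partial z/\partial f_i,\ \partial z/\partial f_j)
\]
are modular functions over $\Qbar$, not all zero at $z$. This identity and its first derivatives show that $\lambda$ and the $\partial\lambda/\partial f_i$ take values in $F$ at $z$. Hence $s(z)$ and the $s_i(z)$ lie in $T\otimes F$.

There is a unique isotropic vector $s'$ with $(s',s(z))=1$ and $(s',s_i(z))=0$ for all $i$. By uniqueness it lies both in $T\otimes F$ and in $\calT_x\otimes F$, and it completes a basis. So $F_T\subset F$, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{K3 surfaces}

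Let $S$ be a projective K3 surface over an algebraically closed field $k\subset\bbC$. Let $T\subset H^2(S(\bbC),\bbQ(1))$ be its rational transcendental lattice, with the negative of the cup product. The period map and the comparison of de Rham bundles are defined over $\bbQ$, see \cite{MP}. So $x$ is defined over $k$, and $\calT_x\otimes k$ is the transcendental part of $H^2_{dR}(S/k)$. Theorem \ref{thm:main} therefore has the following consequence.

\begin{theorem}
Suppose that $S$ has Picard number $\varrho$, and that the ratios of the non-zero periods of its holomorphic $2$-form are algebraic. Then the field generated over $k$ by the numbers
\[
\frac1{2\pi i}\int_c s,\qquad s\in H^2_{dR}(S/k),\quad c\in H_2(S(\bbC),\bbZ),
\]
has transcendence degree at least $(22-\varrho)/2$ over $\bbQ$. In particular, it has transcendence degree at least $11$ when $\varrho=1$. \qed
\end{theorem}

\end{document}
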